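\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title[Descent of Isotropy and Conjecture II for $E_8$]{Descent of Isotropy, and Serre's Conjecture II for $E_8$ beyond Solvable Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a semisimple group over a field $k$. We show that the Tits index of $G$ is unchanged by any Galois extension whose degree is coprime to the torsion primes of $G$. We also show that a group of type $E_8$ which splits over an arbitrary quintic extension becomes isotropic over a solvable one. Over a perfect field of cohomological dimension at most $2$, we deduce that an $E_8$-torsor is trivial once it is split by a tower of extensions each of which is cyclic or of degree at most $6$.
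\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a semisimple algebraic group over a field $k$. Write $S(G)$ for the set of primes which Serre \cite{Serre} attaches to $G$. It is recalled in Section \ref{SG}.

\begin{definition}
A \emph{flag variety} of $G$ is the $k$-variety of parabolic subgroups of $G$ of a given Galois-stable type. A finite extension of $k$ is \emph{admissible} if it is reached by a tower of separable extensions, each of which is cyclic or has degree at most $6$.
\end{definition}

The following question goes back to Weisfeiler \cite{Weisfeiler}; see also \cite{Totaro}.

\begin{description}
\item[W] Suppose that a flag variety $Y$ of $G$ has points over finite extensions $L_1,\dots,L_m$ of $k$, and that the greatest common divisor of their degrees is coprime to $S(G)$. Does $Y$ have a $k$-point?
\end{description}

In this generality the answer is no \cite{Parimala}, but some cases are central open problems. For the variety of Borel subgroups of a group of type $E_8$, {\bf W} is Serre's question on zero cycles of degree one on $E_8$-torsors. This is the one quasisplit type left out of Black's theorem \cite{Black}, and a positive answer would give Serre's Conjecture II \cite[III.3.1]{SerreGC} for $E_8$. For types $C$ and $D$, {\bf W} asks for Springer's theorem for involutions of the first kind \cite{BayerLenstra,BlackQM}. Nokhodkar \cite{Nokhodkar} recently proved that analogue for Galois extensions of odd degree.

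As for Conjecture II, it is known for $E_8$ over particular fields, such as totally imaginary number fields \cite{Chernousov89} and function fields of surfaces \cite{dJHS}. Over a general field of dimension $2$, it is known for torsors split by a cyclic extension of degree $2$, $3$ or $5$ \cite{Gille01}, and for torsors split by an abelian extension \cite{CTGP,CGR}. We know of no earlier result over such fields which descends triviality along a non-solvable extension. We prove two theorems.

\begin{theorem}\label{introE8}
Let $k$ be a perfect field of cohomological dimension at most $2$, and let $G$ be the split group of type $E_8$. For every admissible extension $L/k$, the canonical map
\[
H^1(k,G)\to H^1(L,G)
\]
has trivial kernel.
\end{theorem}

\begin{theorem}\label{introiso}
Let $G$ be a semisimple group over any field $k$, and let $L/k$ be a Galois extension of degree coprime to $S(G)$. Every flag variety of $G$ with an $L$-point has a $k$-point.
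\end{theorem}

Here are two consequences.

\begin{corollary}\label{corII}
Let $k$ be as in \ref{introE8}. Suppose that every nonabelian composition factor of the group of a finite Galois extension of $k$ is the alternating group on five or six letters. Then Conjecture II holds over $k$ for all groups of type $E_8$.
\end{corollary}

\begin{corollary}\label{corfin}
Let $G$ be a semisimple group over a field $k\supset\mathbb F_q$, and let $B$ be a geometrically integral $\mathbb F_q$-variety. Every flag variety of $G$ with a $k(B)$-point has a $k$-point.
\end{corollary}

For classical groups, \ref{introiso} overlaps with Nokhodkar's theorem. Our proof is different and applies equally to anisotropic groups of types ${}^{3,6}D_4$, $E_6$, $E_7$ and $E_8$. We do not prove Conjecture II for $E_8$ in full, because we cannot show that every $E_8$-torsor has an admissible splitting field. Nor does \ref{introiso} say anything about non-Galois extensions.

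The proof of \ref{introiso} uses the twisted norm $z\sigma(z)\cdots\sigma^{n-1}(z)$ familiar from cyclic base change \cite{Kottwitz}. Scavia \cite{Scavia} has used the torus centralizing such a product, with $n=2$, to prove a norm principle. We use this torus to correct an almost arbitrary element $z$ to a cocycle. We then show that the resulting torsor is constant in families, by checking ramification on the affine line as Gille does in \cite{Gille97}.

For \ref{introE8} we use the theta divisor of $E_8$-bundles on the projective line. Its existence in degree one reflects known facts on the Picard group of the moduli stack \cite{Sorger}, but we construct it directly. A splitting field of degree $n$ yields a single equation of degree at most $n$ in $8n$ variables, any solution of which makes the group isotropic. For $n\le 6$ there are enough variables to solve it by the method of Hamilton and Sylvester \cite{Sylvester}.

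Sections \ref{SG} and \ref{GC} collect preliminaries. Section \ref{CY} treats cyclic extensions, and Section \ref{EX} treats extensions of degree $5$ and $6$ for $E_8$. The results above are deduced in Section \ref{ME}.

\section{Properties of Algebraic Groups}\label{SG}

An adjoint semisimple group is a product of Weil restrictions $R_{E_j/k}G_j$ of absolutely simple groups. For $G$ semisimple, $S(G)$ is the union of the sets $S(G_j)$ for its adjoint group, and these are listed below. Note that $2$ always belongs to $S(G)$.

\begin{center}\begin{tabular}{|c|c|c|c|}
\hline Type & $S(G)$ & $\Lambda$ & $e$\\ \hline\hline
$A_{m-1}$ & $2$, prime divisors of $m$ & roots & $2m$\\ \hline
$B_m$ & $2$ & short roots & $4$\\ \hline
$C_m$ & $2$ & long roots & $4$\\ \hline
${}^{1,2}D_m$ & $2$ & $\pm2\varepsilon_i$ & $4$\\ \hline
$G_2$ & $2$ & -- & --\\ \hline
${}^{3,6}D_4$, $F_4$, $E_6$, $E_7$ & $2,3$ & roots & $12,24,24,36$\\ \hline
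$E_8$ & $2,3,5$ & roots & $60$\\ \hline
\end{tabular}\end{center}

For the rest of this section, $k$ has characteristic $0$ and $G$ is absolutely simple and adjoint, with Lie algebra $\g$.

The last two columns have the following meaning. Let $V=\g$, except in type ${}^{1,2}D_m$. In that case $G=PGO^+(A,\tau)$ for an algebra with orthogonal involution \cite[26.A]{KMRT}, and we let $V=A$, with $G$ acting by conjugation. Relative to any maximal torus, $\Lambda$ is a set of weights of $V$, each of multiplicity one. It consists of all the nonzero weights, or of all those of one given length.

For $\lambda\in\Lambda$, the vector $\lambda^\vee=2\lambda/(\lambda,\lambda)$ is a cocharacter, and every cocharacter $x$ satisfies
\begin{equation}\label{casimir}
\sum_{\lambda\in\Lambda}\langle\lambda,x\rangle\lambda^\vee=e\,x,\qquad e=2|\Lambda|/\operatorname{rank}G .
\end{equation}
Indeed, the left side commutes with the Weyl group, so it is a scalar, and its trace is $2|\Lambda|$. All prime factors of $e$ lie in $S(G)$.

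For a field $L\supset k$, let $G(L)^+$ be the normal subgroup of $G(L)$ generated by the unipotent elements.

\begin{lemma}\label{dense}
Let $L/k$ be finite, let $P\subset G_L$ be a proper parabolic subgroup and let $h\in G(L)$. Then $hG(L)^+\cap P(L)$ is Zariski dense in $R_{L/k}P$. In particular $G(L)=G(L)^+P(L)$.
\end{lemma}

\begin{proof}
Let $U^+$ be the unipotent radical of $P$, and $U^-$ that of an opposite parabolic subgroup. They generate $G_L$, so some product map $(U^+\times U^-)^j\to G_L$ is dominant. Its source is an affine space, so $hG(L)^+$ is dense in $R_{L/k}G$. It therefore meets the open cell $R_{L/k}(U^-\times P)$ in a dense subset. Now project to the second factor and use $U^-(L)\subset G(L)^+$.
\end{proof}

An element $g$ is \emph{regular semisimple} if its connected centralizer is a maximal torus. This torus then contains $g$, and it is the only maximal torus which does.

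We also need the set of $g$ whose semisimple part has a connected centralizer of semisimple rank at most $1$. This set is open, and its complement has codimension at least $2$ in $G$. Indeed, the complement is the preimage of a closed set of codimension at least $2$ under the adjoint quotient $G\to T/W$, and all fibers of this map have the same dimension \cite[\S6]{Steinberg}.

\section{Galois Cohomology of Algebraic Groups}\label{GC}

If $L/k$ is Galois with group $\Gamma$, we regard $H^1(\Gamma,G(L))$ as a subset of $H^1(k,G)$. If $\Gamma$ is cyclic of order $n$ with generator $\sigma$, a cocycle is an element $c\in G(L)$ with $c\,\sigma(c)\cdots\sigma^{n-1}(c)=1$. We shall use the following known results.

\begin{description}
\item[Specialization] For $G$ semisimple over a field $\kappa$, reduction gives a bijection $H^1(\kappa[[\pi]],G)\to H^1(\kappa,G)$. The map $H^1(\kappa,G)\to H^1(\kappa((\pi)),G)$ is injective \cite{Nisnevich}.

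\item[The affine line] Let $G$ be semisimple over a field $K$ of characteristic $0$, and let $\xi\in H^1(K(x),G)$. Suppose that at each closed point of $\mathbb A^1_K$ the class $\xi$ extends to the completed local ring. Then $\xi$ comes from $H^1(K,G)$. Indeed $\xi$ extends to $\mathbb A^1_K$ by patching \cite[Lemma 4.1.3]{Harder}. The extension is trivial over the algebraic closure of $K$ \cite{Steinberg}, so it is constant by Raghunathan--Ramanathan \cite{RR}.

\item[Split groups in dimension 2] Let $k$ have characteristic $0$ and cohomological dimension at most $2$. If $H$ is split, semisimple, simply connected and has no factor of type $E_8$, then $H^1(k,H)=1$ \cite{BayerParimala,Gille01,Chernousov03}.

\item[Gille's theorem] Over such a field, an $E_8$-torsor which is split by a cyclic extension of degree $2$, $3$ or $5$ is trivial \cite[Th\'eor\`eme 11]{Gille01}. This builds on \cite{Chernousov89}.
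\end{description}

The split group of type $E_8$ is its own automorphism group. So $E_8$-torsors correspond to groups of type $E_8$, and a torsor is trivial exactly when its group has a Borel subgroup.

\section{Cyclic Extensions}\label{CY}

This section is devoted to the following case of \ref{introiso}.

\begin{theorem}\label{cyclic}
Let $k$ have characteristic $0$, and let $G$ be absolutely simple, adjoint and not of type $G_2$. Let $L/k$ be cyclic of degree $n$ coprime to $S(G)$. Every flag variety of $G$ with an $L$-point has a $k$-point.
\end{theorem}

Thus $n$ is odd and coprime to $e$. Fix a generator $\sigma$ of $\Gamma=\Gal(L/k)$. For a $k$-algebra $F$ write $F_L=L\otimes_kF$. Let $Z=R_{L/k}G$, so that $Z(F)=G(F_L)$. For $z\in Z(F)$ put
\[
\varphi_z=\Int(z)\circ\sigma,\qquad N(z)=z\,\sigma(z)\cdots\sigma^{n-1}(z),\qquad
N_z(t)=t\,\varphi_z(t)\cdots\varphi_z^{n-1}(t).
\]
Then
\begin{equation}\label{ident}
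\varphi_z^n=\Int N(z),\qquad \varphi_z(N(z))=N(z),\qquad N(tz)=N_z(t)N(z).
\end{equation}

Let $U\subset Z$ be the open set where $N(z)$ is regular semisimple. Let $U'\supset U$ be the open set where the semisimple part of $N(z)$ has a connected centralizer of semisimple rank at most $1$.

Over $\bar k$ we have $Z=G^n$, and the components of $N$ are the $n$ cyclic products. These are smooth surjections $G^n\to G$, pointwise conjugate to one another. Hence $U$ is nonempty, and $Z\setminus U'$ has codimension at least $2$.

\subsection*{The torsor attached to an element}

Let $F\supset k$ be a field and let $z\in U(F)$. The connected centralizer $T_z$ of $N(z)$ is a maximal torus of $G$ over $F_L$. By \eqref{ident}, $\varphi_z$ is a descent datum on $T_z$. So $T_z$ comes from an $F$-torus $T$, and $N_z$ is the norm map $T(F_L)\to T(F)$.

\begin{lemma}\label{norm}
There is $t\in T_z(F_L)$ with $N_z(t)=N(z)$. The element $t^{-1}z$ is a cocycle, and its class $D(z)\in H^1(\Gamma,G(F_L))$ does not depend on $t$.
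\end{lemma}

\begin{proof}
The $\sigma$-semilinear operator $z\sigma$ on $V\otimes F_L$ permutes the weight spaces of $T_z$ and preserves lengths of weights. Thus $\Lambda$ is a Galois-stable set of characters of $T$, and it defines an \'etale $F$-algebra $R$. Consider the homomorphisms
\[
\chi:T\to R_{R/F}\mathbb G_m,\quad t\mapsto(\lambda(t))_\lambda,\qquad
\nu:R_{R/F}\mathbb G_m\to T,\quad (a_\lambda)\mapsto\prod\lambda^\vee(a_\lambda).
\]
By \eqref{casimir}, $\nu\chi$ is the $e$-th power map.

The sum of the weight spaces for $\lambda\in\Lambda$ is a free $R_L$-module of rank one. The operator $z\sigma$ acts on it $R$-linearly and $\sigma$-semilinearly, and so multiplies a basis vector by some $d\in R_L^*$. Since $(z\sigma)^n=N(z)$, we obtain $\chi(N(z))=N_{R_L/R}(d)$. Therefore $N(z)^e=N_z(\nu(d))$.

We also have $N(z)^n=N_z(N(z))$. As $e$ and $n$ are coprime, $t$ exists. By \eqref{ident}, $N(t^{-1}z)=1$.

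The group $H^1(\Gamma,T(F_L))$ is killed by $n$. It is also killed by $e$, by Hilbert's Theorem 90 for $R$. So it vanishes, and any other choice of $t$ has the form $t\,y^{-1}\varphi_z(y)$ with $y\in T_z(F_L)$. This replaces $t^{-1}z$ by $y(t^{-1}z)\sigma(y)^{-1}$.
\end{proof}

The class $D(z)$ is compatible with extension of $F$. We next show that it survives a mild degeneration of $T_z$.

\begin{lemma}\label{integral}
Let $\kappa\supset k$ be a field, $O=\kappa[[\pi]]$ and $F=\kappa((\pi))$. Let $z\in Z(O)\cap U(F)$ have reduction $\bar z\in U'(\kappa)$. Then $D(z)$ comes from $H^1(O,G)$. If $\bar z\in U(\kappa)$, then $D(z)$ is the image of $D(\bar z)$.
\end{lemma}

\begin{proof}
Write $g=N(z)$ and $\varphi=\varphi_z$, and view $G$ inside $GL(\g)$. The ring $O_L$ is a product of rings $\kappa'[[\pi]]$, permuted transitively by $\sigma$. We first decompose $g$ over one such factor.

Let $\bar g=s_0u_0$ be the Jordan decomposition of the reduction, and let $H=Z_G(s_0)^\circ$. The map
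\[
G\times H\to G,\qquad (a,y)\mapsto as_0ya^{-1},
\]
is smooth at $(1,u_0)$, because $\Ad(\bar g)-1$ is invertible on $\g/\operatorname{Lie}H$. By Hensel's lemma,
\[
g=su=us,\qquad s=as_0a^{-1},
\]
where $a,u\in G(\kappa'[[\pi]])$, $\bar a=1$, and $\bar u$ is unipotent.

The matrix $s$ is killed by a separable polynomial with coefficients in $\kappa'$. After a finite extension of $\kappa'$, its eigenspaces are the summands given by Hensel's factorization of the characteristic polynomial of $g$. So $s$ is a polynomial in $g$, and the decomposition is unique among those with these properties.

Collecting the factors, we get $g=su$ in $G(O_L)$. Both $s$ and $u$ are fixed by $\varphi$, by uniqueness. They centralize $T_z$, so they lie in $T_z(F_L)$.

The series $v=\sum_j\binom{1/n}{j}(u-1)^j$ converges and is fixed by $\varphi$. It lies in $T_z$. To see this, let $f$ be a polynomial with coefficients in $O_L$ that vanishes on $T_z$. Modulo any power of $\pi$, the value $f(u^m)$ is a polynomial in $m$. It vanishes for all positive integers $m$, hence also for $m=1/n$. Thus $v$ is an integral point of $T_z$ with $N_z(v)=u$. By \ref{norm}, we may now write $s=N_z(t_1)$ with $t_1\in T_z(F_L)$.

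Let $C$ be the connected center of $Z_G(s)^\circ$. It is a $\varphi$-stable subtorus of $T_z$. Define $\rho:T_z\to C$ as follows. If $Z_G(s)^\circ$ is a torus, let $\rho(t)=t^2$. Otherwise it has semisimple rank $1$, and we let $\rho(t)=t\,w(t)$, where $w$ is the nontrivial element of its Weyl group. In either case $\rho$ commutes with $\varphi$ and $\rho(s)=s^2$. Hence $s^2=N_z(\rho(t_1))$ is a norm from $C(F_L)$.

On each factor, $C$ is the conjugate by $a$ of a torus defined over $\kappa'$. Therefore
\[
C(F_L)=\bigl(C(F_L)\cap G(O_L)\bigr)\times\{\lambda(\pi):\lambda\in\operatorname{Hom}_{F_L}(\mathbb G_m,C)\}.
\]
Both factors are $\varphi$-stable and $s^2$ is integral. So $s^2=N_z(t_2)$ for some $t_2\in C(F_L)\cap G(O_L)$. The element
\[
t=v\,s\,t_2^{(1-n)/2}\in T_z(F_L)\cap G(O_L)
\]
satisfies $N_z(t)=u\,s^n s^{1-n}=g$. Thus $D(z)$ is represented by the integral cocycle $t^{-1}z$.

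If $\bar z\in U(\kappa)$, then on each factor $H=T_{\bar z}$ and $T_z=aHa^{-1}$. So $\bar t\in T_{\bar z}$, and the cocycle $t^{-1}z$ reduces to one which represents $D(\bar z)$.
\end{proof}

\subsection*{Constancy}

\begin{proposition}\label{constant}
If $z_0,z_1\in U(k)$ and $z_1z_0^{-1}\in G(L)^+$, then $D(z_0)=D(z_1)$.
\end{proposition}

\begin{proof}
Write $z_1z_0^{-1}=\prod_j\exp X_j$ with $X_j\in\g\otimes L$ nilpotent, and set $r(x)=\prod_j\exp(xX_j)$. Let $K=k(Z)$, and let $\eta\in Z(K)$ be the generic point.

The morphism $Z\times\mathbb A^1\to Z$, $(z,x)\mapsto r(x)z$, is smooth. So the preimage of $Z\setminus U'$ has codimension at least $2$. The closed points of $\mathbb A^1_K$ are points of codimension $1$ of $Z\times\mathbb A^1$. Consequently $r(x)\eta$, which lies in $U(K(x))$, reduces to a point of $U'$ at each of them.

By \ref{integral}, the class $D(r(x)\eta)$ extends to every completed local ring of $\mathbb A^1_K$. It therefore comes from $H^1(K,G)$. Since $\eta$ and $r(1)\eta$ lie in $U(K)$, we may specialize at $x=0$ and $x=1$ by \ref{integral}. This gives $D(\eta)=D(r(1)\eta)$.

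Finally, embed the local ring of $Z$ at $z_0$ in $k[[x_1,\dots,x_d]]$. Then $K$ embeds in $k'=k((x_1))\cdots((x_d))$. The points $\eta$ and $r(1)\eta$ lie in $U(k[[x_1,\dots,x_d]])$, and they reduce to $z_0$ and $z_1$. Applying \ref{integral} $d$ times gives $D(z_0)_{k'}=D(z_1)_{k'}$. The map $H^1(k,G)\to H^1(k',G)$ is injective, and the result follows.
\end{proof}

\begin{proof}[Proof of \ref{cyclic}]
Let $P$ be an $L$-point of the flag variety. We may assume that $P$ is a proper subgroup. The parabolic subgroups $P$ and $\sigma(P)$ have the same type, so they are conjugate under $G(L)$ \cite[4.13]{BorelTits}. By \ref{dense}, there is $r\in G(L)^+$ with $\varphi_r(P)=P$. Then $N(r)$ normalizes $P$, so $N(r)\in P(L)$.

Since $G(k)$ is dense in $G$, we can choose $h\in G(k)$ with $h^n$ regular semisimple. Then $h\in U(k)$, and taking $t=h$ in \ref{norm} shows that $D(h)=1$.

For $p\in P(L)$ we have $N(pr)=N_r(p)N(r)$. Over $\bar k$, this map is the product map $P^n\to P$ followed by a translation. So $pr\in U$ for all $p$ in a nonempty open subset of $R_{L/k}P$. By \ref{dense} we may take such a $p$ in $hG(L)^+$. Put $z=pr$. Then $zh^{-1}\in G(L)^+$, and \ref{constant} gives $D(z)=1$.

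The regular semisimple element $N(z)$ lies in $P$, so $T_z\subset P$. Hence the cocycle $c=t^{-1}z$ of \ref{norm} satisfies $\varphi_c(P)=P$. Since $D(z)=1$, we have $c=b^{-1}\sigma(b)$ for some $b\in G(L)$. Then $bPb^{-1}$ is $\sigma$-stable, and it is the required $k$-point.
\end{proof}

\section{Groups of Type $E_8$}\label{EX}

Here we prove the following statement, which needs no hypothesis on cohomological dimension.

\begin{theorem}\label{fivesix}
Let $G$ be a group of type $E_8$ over a field $k$ of characteristic $0$. Suppose that $G$ splits over an extension $L/k$ of degree $n$.
\begin{enumerate}
\item If $n=5$, then $G$ becomes isotropic over a solvable extension of $k$.
\item If $n=6$, then $G$ becomes isotropic over a tower of extensions of degree at most $5$.
\end{enumerate}
\end{theorem}

Until the proof of \ref{fivesix}, the degree $n$ is arbitrary. Write $L=k(\theta)$, and let $q\in k[x]$ be the minimal polynomial of $\theta$.

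A \emph{root element} is a geometric conjugate of a nonzero root vector. Normalize the invariant form on $\g$ so that $(a,f)=1$ for an $\mathfrak{sl}_2$-triple $(a,[a,f],f)$ with $a$ a root element. For every root element $a$ and every $X$ we then have
\begin{equation}\label{extremal}
(\ad a)^3=0,\qquad [a,[a,X]]=-2(a,X)\,a .
\end{equation}

The split algebra $\g\otimes L$ contains $\mathfrak{sl}_9$ as a subalgebra generated by root spaces. Let $\mathfrak a$ be the $L$-span of the matrix units $E_{12},\dots,E_{19}$. Its nonzero geometric points are nilpotent matrices of rank one, so they are root elements. We regard $\mathfrak a$ as a $k$-vector space of dimension $8n$.

\subsection*{Lattices}

Let $F\supset k$ be a field, and write $\g[x]=\g\otimes F[x]$. A \emph{Lie lattice} is a finitely generated $F[x]$-submodule of $\g\otimes F(x)$, of full rank, which is closed under the bracket. Call it \emph{special} if it contains a nonzero element that vanishes at $x=\infty$.

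\begin{lemma}\label{special}
If there is a special Lie lattice over $F$, then $G_F$ is isotropic.
\end{lemma}

\begin{proof}
Let $X\ne0$ be an element of the lattice which vanishes at infinity. Since $\ad X$ preserves the lattice, the non-leading coefficients of its characteristic polynomial lie in $F[x]$. They vanish at infinity, so they are zero. Evaluating $X$ at a general point of $F$ gives a nonzero nilpotent element of $\g\otimes F$. Now apply the Jacobson--Morozov theorem.
\end{proof}

The completion of $k[x]$ at $q$ is $L[[x-\theta]]$. For $v\in\mathfrak a\otimes_kF$, let $M(v)$ be the Lie lattice which agrees with $\g[x]$ away from $q$, and whose completion at $q$ is
\[
\exp\Bigl(\frac{\ad v}{x-\theta}\Bigr)\,(\g\otimes F_L)[[x-\theta]].
\]
By \eqref{extremal}, $q^2\g[x]\subset M(v)\subset q^{-2}\g[x]$. The exponential has determinant $1$. So $M(v)$ defines a subspace of half the dimension in
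\[
W=q^{-2}\g[x]/q^2\g[x],
\]
and $v\mapsto M(v)$ is a morphism from the affine space $\mathfrak a$ to a Grassmannian of $W$.

The elements of $q^{-2}\g[x]$ which vanish at infinity form a subspace $W^-$ of $W$, also of half the dimension. A lattice between $q^2\g[x]$ and $q^{-2}\g[x]$ is special exactly when it meets $W^-$ nontrivially. On the Grassmannian this condition defines a divisor, whose complement is an affine space.

The lattice $M(0)=\g[x]$ is not special. So there is a unique squarefree polynomial $\Theta$ on $\mathfrak a$, with coefficients in $k$ and $\Theta(0)=1$, such that
\[
M(v)\text{ is special}\iff\Theta(v)=0 .
\]

\begin{proposition}\label{theta}
The polynomial $\Theta$ has degree at most $n$.
\end{proposition}

\begin{proof}
Over $\bar k$ we have $\mathfrak a\otimes_k\bar k=\bigoplus_{i=1}^n\mathfrak a_i$, with one summand for each root $\theta_i$ of $q$. It suffices to show that $\Theta$ has degree at most $1$ in the variables of each $\mathfrak a_i$.

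Fix $i$, and put $s=x-\theta_i$. Let $\Omega$ be an algebraic closure of the function field of $\bigoplus_{j\ne i}\mathfrak a_j$, and give the components $j\neq i$ their generic values in $\Omega$. Then $\Theta$ becomes a polynomial on $\mathfrak a_i\otimes\Omega$. It is still squarefree, by Gauss's lemma and because the characteristic is $0$. So it suffices to show that its zero set is given by an equation $1+\ell(a)=0$ with $\ell$ linear.

Let $M'$ be the lattice obtained for $a=0$. It is not special, since $\Theta(0)=1$. Together with the standard lattice at infinity, it gives the adjoint bundle of a $G$-bundle on $\mathbb P^1_\Omega$. By Grothendieck's theorem \cite{Grothendieck}, this $G$-bundle is induced by a cocharacter. If the cocharacter were nonzero, the adjoint bundle would have a summand of positive degree, and $M'$ would be special. So the $G$-bundle is trivial.

Thus there is $\gamma\in G(\Omega(x))$, regular at $\infty$ and at $\theta_i$, with $\Ad(\gamma)M'=\g[x]$. We may assume $\gamma(\theta_i)=1$, and we write
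\[
\gamma=\exp\bigl(sY+O(s^2)\bigr),\qquad Y\in\g\otimes\Omega .
\]

Now let $a\in\mathfrak a_i\otimes\Omega$ be nonzero, and put $\Lambda_a=\exp(s^{-1}\ad a)\,\g[[s]]$. Applying $\Ad(\gamma)$ does not affect speciality. So $\Theta(a)=0$ if and only if the following lattice $M''$ is special: it is standard away from $\theta_i$, and its completion at $\theta_i$ is $\Ad(\gamma)\Lambda_a$.

Choose an $\mathfrak{sl}_2$-triple $(a,[a,f],f)$ and put $c=(a,Y)$. Then $\gamma=\exp(csf)\exp(X)$, where $X\in s\g[[s]]$ and $(a,X)\in s^2\Omega[[s]]$. By \eqref{extremal},
\[
\exp(-s^{-1}\ad a)X=X-s^{-1}[a,X]-s^{-2}(a,X)\,a\in\g[[s]].
\]
So $X\in\Lambda_a$. As $\Lambda_a$ is a complete Lie subalgebra, $\exp(\ad X)$ preserves it. Therefore $\Ad(\gamma)\Lambda_a=\Ad(m)\,\g[[s]]$, where $m$ is the following element of the group $SL_2$ given by the triple:
\[
m=\begin{pmatrix}1&0\\cs&1\end{pmatrix}\begin{pmatrix}1&s^{-1}\\0&1\end{pmatrix}
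=\begin{pmatrix}1&s^{-1}\\cs&1+c\end{pmatrix}.
\]

Suppose that $1+c\ne0$, and put $b=(1+c)^{-1}$. Then
\[
m=\begin{pmatrix}1&bs^{-1}\\0&1\end{pmatrix}\begin{pmatrix}b&0\\cs&1+c\end{pmatrix}.
\]
The second factor is integral at $\theta_i$, and the first is regular on $\mathbb P^1\setminus\{\theta_i\}$. So $M''$ is the image of $\g[x]$ under the first factor, and it is not special.

Suppose instead that $1+c=0$. Then $\Ad(m)f=-s^{-2}a$. This element lies in $M''$ and vanishes at infinity, so $M''$ is special.

Hence the zero set is given by $1+(a,Y)=0$, as required.
\end{proof}

Write $\Theta=1+c_1+\dots+c_n$, with $c_j$ homogeneous of degree $j$.

\begin{lemma}\label{radical}
Suppose that $c_1,\dots,c_{n-1}$ have a common zero $v\neq0$ in $\mathfrak a\otimes_k F$. Then $G$ is isotropic over $F$, or over an extension of $F$ obtained by extracting an $n$-th root.
\end{lemma}

\begin{proof}
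We have $\Theta(\lambda v)=1+c_n(v)\lambda^n$. If $c_n(v)\ne0$, adjoin a root $\lambda$ of this polynomial and apply \ref{special} to $M(\lambda v)$.

Suppose that $c_n(v)=0$. The map $\lambda\mapsto M(\lambda v)$ is not constant, and it extends to a morphism from $\mathbb P^1_F$ to the Grassmannian. Its image cannot lie in an affine space. No finite value of $\lambda$ gives a special lattice, so the $F$-point $\lambda=\infty$ does. Stability under $F[x]$ and under the bracket are closed conditions. So this point is a special Lie lattice over $F$, and \ref{special} applies again.
\end{proof}

\subsection*{Solving the equations}

The next lemma is classical \cite{Sylvester}. We include the count, since there is only one variable to spare.

\begin{lemma}\label{hamilton}
Let $F$ be a field in which every nonconstant polynomial of degree at most $d$ has a root. Forms of degrees $1,2,\dots,d$ over $F$ have a nontrivial common zero if $d=4$ and there are at least $11$ variables, or if $d=5$ and there are at least $47$ variables.
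\end{lemma}

\begin{proof}
Say that a system has type $(a_1,a_2,\dots)$ if it has $a_j$ forms of degree $j$. Remove one form of highest degree, and let $(b_1,b_2,\dots)$ be the type of what remains. It is enough to find a plane on which the remaining forms vanish, because the removed form has a zero on any plane.

To find the plane, choose a common zero $v\neq0$ of the remaining forms, and look for a second vector $w$ in a hyperplane not containing $v$. A form of degree $j$ vanishes on the span of $v$ and $w$ when $j$ forms in $w$, of degrees $1,\dots,j$, vanish. So $w$ must solve a system of type
\[
\Bigl(1+\sum_{j\ge1}b_j,\ \sum_{j\ge2}b_j,\ \sum_{j\ge3}b_j,\ \dots\Bigr).
\]
This type dominates $(b_1,b_2,\dots)$, so any number of variables which suffices for $w$ also suffices for $v$. Iterating, we get
\[
(1,1,1,1)\to(4,2,1)\to(7,2)\to(9,1)\to(10)
\]
and
\begin{align*}
(1,1,1,1,1)&\to(5,3,2,1)\to(11,5,2)\to(18,6,1)\to(25,6)\to(31,5)\\
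&\to(36,4)\to(40,3)\to(43,2)\to(45,1)\to(46).
\end{align*}
The final systems are linear, and they are solvable in $11$ and $47$ variables respectively.
\end{proof}

\begin{proof}[Proof of \ref{fivesix}]
Let $F\subset\bar k$ be the union of all towers of extensions of degree at most $n-1$. The space $\mathfrak a$ has dimension $40$ if $n=5$, and $48$ if $n=6$. By \ref{hamilton}, the forms $c_1,\dots,c_{n-1}$ have a nontrivial common zero over $F$, and hence over one such tower. Now apply \ref{radical}.

For $n=5$, extensions of degree at most $4$ and fifth roots are solvable. For $n=6$, a sixth root is obtained from a square root and a cube root.
\end{proof}

\begin{remark}
For $n=7$ we have $56$ variables, far fewer than the recursion in \ref{hamilton} requires. This is the only reason for the bound $6$ in \ref{introE8}.
\end{remark}

\section{Main Results}\label{ME}

\begin{proof}[Proof of \ref{introiso}]
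We may assume that $G$ is adjoint. Write $G=\prod R_{E_j/k}G_j$ with each $G_j$ absolutely simple. The flag variety is then $\prod R_{E_j/k}Y_j$, where $Y_j$ is a flag variety of $G_j$. Each $E_j\otimes_kL$ is a product of Galois extensions of $E_j$ of degree dividing $[L:k]$. So we may assume that $G$ is absolutely simple.

Suppose first that $k$ has characteristic $0$. The group $\Gal(L/k)$ has odd order, so it is solvable \cite{FeitThompson}. Thus $L/k$ is a tower of cyclic extensions. The set $S(G)$ does not grow under field extension, so we may apply \ref{cyclic} to each step.

This leaves type $G_2$. Such a group is isotropic exactly when it is split, and exactly when the norm form of its Cayley algebra is isotropic \cite[\S\S25, 33]{KMRT}. So Springer's theorem applies.

Now let $k$ have positive characteristic. Let $O$ be a complete discrete valuation ring with residue field $k$ and with fraction field $K$ of characteristic $0$. The automorphism group of a split semisimple group is smooth. So $G$ lifts to a semisimple $O$-group of the same type, and its flag variety lifts to a smooth projective $O$-scheme $\mathcal Y$.

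The extension $L$ lifts to an unramified Galois extension $K'/K$ of the same degree. By Hensel's lemma, $\mathcal Y(K')\neq\emptyset$. The case of characteristic $0$ gives $\mathcal Y(K)\ne\emptyset$, and properness gives $\mathcal Y(k)\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of \ref{introE8}]
Suppose first that $k$ has characteristic $0$. Every finite extension $F$ of $k$ has cohomological dimension at most $2$.

An isotropic group of type $E_8$ over such an $F$ is split. Indeed, its torsor reduces to a proper Levi subgroup $M$ of the split group. The quotient $M/[M,M]$ is a split torus, so the torsor reduces further to $[M,M]$. This group is split and simply connected with no factor of type $E_8$, so its torsors are trivial.

Call a finite extension $F'/F$, with $F$ finite over $k$, \emph{good} if every group of type $E_8$ over $F$ which splits over $F'$ is split. Towers of good extensions are good, and so are subextensions of good extensions.

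Cyclic extensions of degree $2$, $3$ or $5$ are good by Gille's theorem. Cyclic extensions of prime degree at least $7$ are good by \ref{introiso}, applied to the variety of Borel subgroups. Hence all solvable extensions are good, and in particular all extensions of degree at most $4$.

A group split by an extension of degree $5$ becomes isotropic over a solvable extension, by \ref{fivesix}(1). It is then split over that extension, and so it is split. Thus extensions of degree $5$ are good. The same argument with \ref{fivesix}(2) shows that extensions of degree $6$ are good. It follows that all admissible extensions are good.

Now let $k$ be perfect of positive characteristic, and let $K$ be the fraction field of the ring of Witt vectors $W(k)$. The surjection from the absolute Galois group of $K$ to that of $k$ splits; see \cite{KPR} or \cite[II.4.3, Exercises]{SerreGC}. So there is an algebraic extension $K_\infty/K$ with residue field $k$ whose absolute Galois group maps isomorphically to that of $k$. In particular $K_\infty$ has cohomological dimension at most $2$.

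Let $\mathcal G$ be a lift to $W(k)$ of a group of type $E_8$ which is split by an admissible extension $L/k$. It splits over the unramified lift of $L$, and hence over an admissible extension of $K_\infty$. By the case of characteristic $0$, it has a Borel subgroup over a finite subextension of $K_\infty/K$. That subextension has residue field $k$. Since the scheme of Borel subgroups is proper, $\mathcal G_k$ has a Borel subgroup, and so it is split.
\end{proof}

\begin{proof}[Proof of \ref{corII}]
An extension whose Galois group is the alternating group on five letters is an extension of degree $5$ followed by a solvable one. For six letters, it is an extension of degree $6$ followed by one of the previous kind. So a composition series shows that every finite Galois extension of $k$ is admissible.

By \ref{introE8}, $H^1(k,G)=1$ for the split group $G$ of type $E_8$. Therefore every group of type $E_8$ over $k$ is split, and it has no nontrivial torsors.
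\end{proof}

\begin{proof}[Proof of \ref{corfin}]
By the Lang--Weil estimates, $B$ has a smooth $\mathbb F_{q^\ell}$-point for some prime $\ell\notin S(G)$. Let $L$ be the compositum of $k$ and $\mathbb F_{q^\ell}$. It is Galois over $k$, of degree $1$ or $\ell$.

The flag variety is proper and receives a rational map from $B_L$. By the Lang--Nishimura lemma it has an $L$-point, and \ref{introiso} gives a $k$-point.
\end{proof}

\end{document}
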